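\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\spr}{spread}

\title{Computing $\ell_p$-contraction fixed points on convex sets\\ in time independent of $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cX\subset\R^d$ be a compact convex set of radius $R$, let $f:\cX\to\cX$ be $\ell_p$-nonexpansive, and put $L=\log(dR/\eps)$. For even $p$, Daskalakis, Farina and Zhang find an $\eps$-approximate fixed point in time $\poly(d,p,L)$. We remove the dependence on $p$, at a quasi-polynomial cost in the dimension. For every even $p$ our algorithm takes time $(dL)^{O(\log d)}$, and it takes time $d^{O(\log d)}\poly(L)$ whenever $p$ has $\poly(d)$ bits. These bounds, and the bound $\poly(d,p,L)$, extend to all real $p\ge1$ with an extra factor $2^{O(L/p)}$, which is constant for $p\gtrsim L$. The proof extracts from an expected fixed point a single coordinate in which a guess is not at its worst, and then amplifies this information recursively.
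\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

A self-map $f$ of a compact convex set $\cX\subset\R^d$ is a \emph{contraction} if it shrinks all distances by a factor $1-\gamma<1$, and is \emph{nonexpansive} if it increases none. A contraction has exactly one fixed point~\cite{Ban22}. Iterating the map approaches that point, but the number of steps scales with $1/\gamma$. In applications such as simple stochastic games~\cite{Con92}, $1/\gamma$ is exponentially large. One therefore asks for a point with $\norm{f(x)-x}\le\eps$ in time that depends only logarithmically on $1/\eps$ and $1/\gamma$. In this introduction, $L=\log(dR/\eps)$, where $R$ measures the size of $\cX$.

For the Euclidean norm, the ellipsoid method achieves this~\cite{STW93}. For the other $\ell_p$-norms, polynomial \emph{query} bounds came first~\cite{CLY25,HLSW25}. Daskalakis, Farina and Zhang~\cite{DFZ26} then gave a $\poly(d,p,L)$-time algorithm for every even $p$ and every well-described convex set.

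Later progress has concerned the cube. For $p=\infty$, Soleymani and Farina~\cite{SF26} obtained quasi-polynomial time and OpenAI~\cite{Ope26} obtained polynomial time; see also Fearnley's exposition~\cite{Fea26}. Chen and Daskalakis~\cite{CD26} solved the case $p=1$. Fan and Kim~\cite{FK26} solved every fixed $1\le p<\infty$, with an exponent depending on $p$. The polynomial-time algorithms among these act on the coordinates separately, through medians, quantiles or changes of variable, and such operations do not preserve a general convex set. For general $\cX$ and finite $p$, the best bound we know of is still that of~\cite{DFZ26}. It needs $p$ to be even, and it is exponential in the bit length of $p$.

\subsection{Main result and technical overview}

Our main result keeps the general domain and removes the dependence on $p$.

\begin{theorem}[Main result, informal; formal statement in Theorem~\ref{th:main}]\label{th:informal}
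For every $p\in[1,\infty]$, an $\eps$-approximate fixed point of an $\ell_p$-nonexpansive self-map of a well-described convex set can be found in time
\[
(dL)^{O(\log d)}\cdot 2^{O(L/p)} .
\]
For even $p$ the second factor can be dropped. The first factor can be replaced by $\poly(d,p,L)$, or by $(d\log 2p)^{O(\log d)}\poly(L)$.
\end{theorem}

For example, when $p$ is even and of order $2^d$, the running time falls from $2^{O(d)}\poly(L)$ to $d^{O(\log d)}\poly(L)$. For every real $p$ between $L/\log(dL)$ and $\poly(d,L)$, the running time is polynomial. The theorem does \emph{not} give polynomial time uniformly in $p$, and for a constant $p$ that is not even it is still exponential in $L$. We return to both gaps in Section~\ref{sec:discussion}.

We now sketch the proof for large $p$. We may assume that the map is a contraction, with fixed point $y$. Let $a_1,\dots,a_n$ be the $n=2d$ signed coordinate vectors. We keep a guess $b_u$ for each number $\ip{a_u,y}$, and write $e_u=b_u-\ip{a_u,y}$ for its error. The guesses need not be consistent with any point. If all the errors are nearly equal, then the minimizer of
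\[
M_b(x)=\max_u\,(\ip{a_u,x}-b_u)
\]
over $\cX$ is close to $y$. So our aim is to equalize the errors.

\paragraph{Step 1: excluding one index.}
Suppose first that $p=\infty$, and let $x$ minimize $M_b$ over $\cX$. Since $f(x)\in\cX$, some index $u$ attaining $M_b(x)$ has $\ip{a_u,f(x)}\ge\ip{a_u,x}$. Unless $x=y$, this $u$ cannot have the largest error, because $f$ would then fail to move $x$ closer to $y$. For finite $p$, a single query does not give such an index. However, if the errors range over an interval of length about $D$, then only a window of width $O(LD/p)$ around the minimum of $M_b$ matters. On that window the potential $\norm{x-y}_p^p$ is close to a polynomial of degree $O(L)$, \emph{however large $p$ is}. We use the expected fixed point algorithm of~\cite{DFZ26} on the window, and read off an index whose error is at least $D/p$ below the maximum.

\paragraph{Step 2: amplification.}
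Correcting the guess in steps of $D/p$ would again cost a factor $p$. We need an index whose error is below the maximum by about $D/\log d$. To find one, we turn a procedure whose answer has at least $\alpha$ errors above it into a procedure whose answer has at least $2\alpha$, and we repeat this $\log n$ times. The new procedure calls the old one at perturbed guesses. It chooses the perturbations by multiplicative weights~\cite{LW94}, over short lists of claims about the errors. If its answer were bad, a random list of true claims would gain more weight than exists in total.

Step 2 borrows its main ingredients from~\cite{Ope26}, as presented in~\cite{Fea26}: experts holding a few claims, a convex potential for choosing queries, and a recursion of logarithmic depth. Recursion as a source of more reliable feedback appears earlier in~\cite{SF26}. The difference is in the feedback. On the cube, a query rules out half of the signed coordinates, and those algorithms use this. Our version works when each query rules out only one. Step 1 is in the spirit of rescaling methods for linear programming~\cite{Chu15}, in which a failed search identifies one small coordinate.

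\subsection{Generalizations}

We prove the theorem for all norms of the form $x\mapsto\norm{Ax}_p$ with $A$ given. The number of rows of $A$ then takes the place of $d$. The exponent $p$ need not be known, provided it is even or large (Theorem~\ref{th:unknown}). The map need not be continuous, provided it contracts distances to its fixed point (Theorem~\ref{th:quasi}).

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation and computational model}

We write $[n]=\{1,\dots,n\}$ and $z_+=\max(z,0)$. Our model is that of~\cite{DFZ26}. Arithmetic on reals has unit cost, and maps are evaluation oracles. The set $\cX\subset\R^d$ is \emph{well-described}: it is compact and convex, it has a separation oracle, it lies in the Euclidean ball of radius $R\ge1$ about the origin, and it contains some ball of radius $1/R$. We assume $d\ge2$ and $0<\eps\le1$.

Throughout, $A\in\R^{m\times d}$ is a given matrix of rank $d$ whose rows have Euclidean norm at most $R$. The $\ell_p$-norm is the case $A=I$. Let $n=2m$, let $a_1,\dots,a_m$ be the rows of $A$, and let $a_{m+i}=-a_i$. Thus $\norm{Av}_p^p=\sum_{u\in[n]}\ip{a_u,v}_+^p$ for finite $p$. Set
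\[
S=2R^2,\qquad L=\lceil\ln(nR/\eps)\rceil,\qquad \gamma=\frac{\eps}{4nR^2},\qquad p_{\max}=\max\Big\{CL,\ \frac{\ln n}{\gamma}\Big\}.
\]
Here $C$ is a large absolute constant, fixed in the proof of Lemma~\ref{lem:oracle}. Note that $|\ip{a_u,x-x'}|\le S$ for all $x,x'\in\cX$, and that $\log p_{\max}=O(L)$.

For $b\in\R^n$, let $M_b(x)=\max_u(\ip{a_u,x}-b_u)$. The ellipsoid method~\cite{GLS88} finds a point of $\cX$ that minimizes $M_b$ to within $\delta$, in time $\poly(n,\log(R+1/\delta))$.

\subsection{Contractions}

A map $f:\cX\to\cX$ is \emph{$(A,p)$-nonexpansive} if $\norm{A(f(x)-f(x'))}_p\le\norm{A(x-x')}_p$ for all $x,x'\in\cX$. An \emph{$\eps$-approximate fixed point} is a point $x\in\cX$ with $\norm{A(f(x)-x)}_p\le\eps$. Our algorithms use only the following property.

\begin{definition}
A map $g:\cX\to\cX$ is \emph{$p$-admissible for $y\in\cX$} if $1\le p\le p_{\max}$ and
\begin{equation}\label{eq:admissible}
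\norm{A(g(x)-y)}_p^p\le(1-\gamma)\norm{A(x-y)}_p^p\qquad\text{for all }x\in\cX.
\end{equation}
To \emph{locate $y$} means to find $x\in\cX$ with $\norm{A(x-y)}_\infty\le\eps/(2n)$.
\end{definition}

\begin{fact}\label{fact:reduce}
Let $f$ be $(A,p)$-nonexpansive with $p\in[1,\infty]$, and let $x^\circ\in\cX$. Let $y$ be the fixed point of the contraction $g=(1-2\gamma)f+2\gamma x^\circ$. Then $g$ is $\bar p$-admissible for $y$, where $\bar p=\min(p,p_{\max})$. Every point that locates $y$ is an $\eps$-approximate fixed point of $f$.
\end{fact}

\begin{proof}
We have $\norm{A(g(x)-y)}_p\le(1-2\gamma)\norm{A(x-y)}_p$, which gives~\eqref{eq:admissible} when $\bar p=p$. Otherwise $\norm{v}_p\le\norm{v}_{\bar p}\le m^{1/\bar p}\norm{v}_p\le e^\gamma\norm{v}_p$ on $\R^m$. So $g$ shrinks the $\bar p$-distance to $y$ by the factor $e^\gamma(1-2\gamma)\le e^{-\gamma}$, and $e^{-\gamma\bar p}\le e^{-2\gamma}\le1-\gamma$. For the last claim,
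\[
\norm{A(f(x)-x)}_p\le\norm{A(f(x)-g(x))}_p+2\norm{A(x-y)}_p\le2\gamma mS+n\norm{A(x-y)}_\infty\le\eps.\qedhere
\]
\end{proof}

\subsection{Expected fixed points}

An operator $G:\cX\to\R^d$ is \emph{monotone} if $\ip{G(x)-G(x'),x-x'}\ge0$ for all $x,x'$. We use the following theorem as a black box. It places no continuity assumption on the self-map.

\begin{theorem}[{\cite[Theorem 3.3]{DFZ26}}]\label{th:efp}
Let $\cX$ be well-described, let $\tilde g:\cX\to\cX$, and let $\Lambda\gtrsim\sqrt d$. Let $\Psi:\cX\to\R^k$ be $\Lambda$-Lipschitz and $\Lambda$-bounded, with first coordinates $(1,x)$. In time $\poly(d,k,\log(R\Lambda/\eta))$ one can compute a finitely supported distribution $\mu$ on $\cX$ such that
\[
\E_{x\sim\mu}\ip{G(x),x-\tilde g(x)}\le\eta
\]
for every monotone operator $G=B\Psi$ whose matrix $B$ has Frobenius norm at most $\Lambda$.
\end{theorem}

We need it for sums of functions of one linear form each. A \emph{$\Lambda$-dictionary} is a list of $\Lambda$-Lipschitz functions $\chi_1,\dots,\chi_k:\R\to[-1,1]$. It \emph{$\xi$-represents} a function $\psi:\R\to\R$ if some nondecreasing function $\alpha_0+\sum_j\alpha_j\chi_j$, with all $|\alpha_j|\le\Lambda$, is within $2\xi$ of $\psi$ on all of $\R$.

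\begin{lemma}\label{lem:ridge}
Suppose we are given a map $\tilde g:\cX\to\cX$, numbers $0<\delta\le nS$ and $0<\eta\le1$, a $\Lambda$-dictionary of size $k$, and affine functions $t_u$ with gradients $a_u/\delta$, for $u$ in a subset of $[n]$. Put $\xi=\eta\delta/(nS)$. In time $\poly(n,k,\log(R\Lambda/\xi))$ one can compute a finitely supported $\mu$ with
\[
\E_{x\sim\mu}\ip{\nabla\bar Q(x),x-\tilde g(x)}\le3\eta
\]
for every $\bar Q(x)=\sum_u\varphi_u(t_u(x))$ in which each derivative $\varphi_u'$ is $\xi$-represented by the dictionary.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{th:efp} with the features $1$, $x$, and all $\chi_j(t_u(x))$. The Lipschitz and norm bounds it needs are $\poly(n,k,R,\Lambda,1/\delta)$. Let $P_u$ be the nondecreasing function representing $\varphi_u'$. Then $G(x)=\delta^{-1}\sum_uP_u(t_u(x))\,a_u$ is monotone and is linear in the features. Finally, $|\ip{G(x)-\nabla\bar Q(x),x-\tilde g(x)}|\le n\cdot2\xi\cdot S/\delta=2\eta$.
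\end{proof}

\subsection{Discrete convex minimization}

A function $\Phi$ on an integer box is \emph{L$^\natural$-convex} if
\[
\Phi(w)+\Phi(w')\ge\Phi\big(\lceil(w+w')/2\rceil\big)+\Phi\big(\lfloor(w+w')/2\rfloor\big)
\]
for all $w,w'$, with rounding done in each coordinate.

\begin{theorem}[{\cite[Section 10.3]{Mur03}}]\label{th:murota}
An L$^\natural$-convex function on $\{0,\dots,\Delta\}^n$ can be minimized exactly with $\poly(n,\log\Delta)$ evaluations and arithmetic operations.
\end{theorem}

\section{Exclusion oracles and main result}\label{sec:main}

\subsection{Amplifying an exclusion oracle}

This subsection is purely combinatorial. Fix a hidden vector $h\in\Z^n$, and for $z\in\Z^n$ write $e(z)=h-z$.

\begin{definition}[Exclusion oracle]
An \emph{exclusion oracle} receives $z\in\Z^n$ and returns an index $u\in[n]$. The answer is \emph{valid} if $e_u(z)<\max_ve_v(z)$.
\end{definition}

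\begin{theorem}\label{th:amplify}
Let $J=\lceil\log_2n\rceil$. There is a deterministic algorithm that, given $z\in\Z^n$, an integer $\Delta\ge2$ and an exclusion oracle, returns an index $u$ in time $(n\log_2\Delta)^{O(\log n)}$. It queries only points of $z+\{0,\dots,J\Delta\}^n$. If all the answers are valid, then
\[
e_u(z)\le\max_ve_v(z)-\Delta .
\]
\end{theorem}

\begin{proof}
Call an index $u$ \emph{$j$-good at $z$} if $e_u(z)\le\max_ve_v(z)-\Delta$, or if at least $2^j$ indices $v$ have $e_v(z)>e_u(z)$. A valid answer is $0$-good. Since $2^J\ge n$, a $J$-good index satisfies the conclusion. Let $\mathsf A_0$ be the oracle. We build $\mathsf A_{j+1}$ from $\mathsf A_j$, so that it returns a $(j+1)$-good index whenever its calls to $\mathsf A_j$ return $j$-good indices.

\emph{Experts.} Let $k=\lceil\log_2(32n^2)\rceil$. An \emph{expert} is either the empty list or a list
\[
\tau=\big((u_1,g_1),\dots,(u_k,g_k)\big)\in([n]\times[\Delta])^k .
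\]
The pair $(u_i,g_i)$ should be read as the claim that $e_{u_i}(z)$ exceeds the error of our eventual answer by $g_i$. For $w\in\Z_{\ge0}^n$, define
\[
s_\tau(w)=\max\Big\{0,\ \max_i\,(g_i-w_{u_i})\Big\}.
\]
The expert is \emph{active} at $w$ if $s_\tau(w)>0$. It \emph{blames} $v$ at $w$ if some $i$ has $u_i=v$ and $g_i-w_v=s_\tau(w)$. The empty expert is never active and blames no index.

Each expert has a weight $\omega_\tau$, initially $1$, and $\Omega$ denotes the current total weight. Put
\[
\ell=\big\lceil\log_2\big((n\Delta)^k+1\big)\big\rceil,\qquad\theta=\frac1{16n^2},\qquad N=8n\ell .
\]

\emph{The procedure $\mathsf A_{j+1}(z)$.} Repeat the following round until $N$ votes have been cast.
\begin{enumerate}
\item Find a minimizer $w\in\{0,\dots,\Delta\}^n$ of
\[
\Phi(w)=\sum_\tau\omega_\tau s_\tau(w)+\theta\,\Omega\sum_vw_v ,
\]
and let $v=\mathsf A_j(z+w)$.
\item If $w_v>0$, halve the weight of every expert that blames $v$ at $w$. Call this a \emph{penalty round}.
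\item If $w_v=0$, cast a vote for $v$, and double the weight of every expert that is active at $w$.
\end{enumerate}
Return an index with the most votes.

\emph{The total weight.} Truncating the coordinates of $w$ at $\Delta$ changes no score. So the minimizer also minimizes $\Phi$ over all of $\Z_{\ge0}^n$. Adding $1$ to every coordinate lowers the score of each active expert by $1$ and leaves the other scores unchanged. Hence the active experts have weight at most $n\theta\Omega$. If $w_v>0$, subtracting $1$ from $w_v$ raises by $1$ the scores of exactly those experts that blame $v$. Hence these experts have weight at least $\theta\Omega$.

Thus a vote multiplies $\Omega$ by at most $1+n\theta$, and a penalty round multiplies it by at most $1-\theta/2$. Since $Nn\theta=\ell/2$, we have $(1+n\theta)^N\le2^\ell$. After $T'$ penalty rounds, therefore,
\begin{equation}\label{eq:total}
1\le\Omega\le2^{2\ell}(1-\theta/2)^{T'},
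\end{equation}
where the lower bound comes from the empty expert. It follows that $T'\le4\ell/\theta=64n^2\ell$. So the procedure stops after $T=O(n^2\ell)$ rounds, whatever answers it receives.

\emph{Correctness.} Suppose that every call to $\mathsf A_j$ returned a $j$-good index, but the output $u$ is not $(j+1)$-good at $z$. Let $V=\{v:e_v(z)>e_u(z)\}$. Then
\begin{equation}\label{eq:bad}
|V|<2^{j+1}\qquad\text{and}\qquad e_u(z)>\max_ve_v(z)-\Delta .
\end{equation}
Consider any round whose answer $v$ satisfies $e_v(z+w)\ge e_u(z)$, and call it \emph{relevant}. Since $w\ge0$, the second part of~\eqref{eq:bad} rules out the first alternative in the definition of $j$-good. So the set
\[
V'=\{v':e_{v'}(z+w)>e_v(z+w)\}
\]
has at least $2^j$ elements. Also $V'\subseteq V$, again because $w\ge0$. Hence $V'$ contains more than half of $V$.

Every vote for $u$ is cast in a relevant round, and there are at least $N/n=8\ell$ such votes. In particular, $V$ is nonempty. With the entire run now fixed, draw $u_1,\dots,u_k$ independently and uniformly from $V$, and set $g_i=e_{u_i}(z)-e_u(z)$. By~\eqref{eq:bad}, $g_i\in[\Delta]$, so this defines a random expert $\tau$. It satisfies
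\[
g_i-w_{u_i}=e_{u_i}(z+w)-e_u(z)\qquad\text{for all }w .
\]
This identity shows that $\tau$ cannot blame the answer in a round that is not relevant. In a relevant round, with probability at least $1-2^{-k}$ some $u_i$ lies in $V'$. When that happens, $\tau$ is active and does not blame the answer. At the end of the run, therefore,
\[
\E\log_2\omega_\tau\ \ge\ 8\ell(1-2^{-k})-64n^2\ell\cdot2^{-k}\ \ge\ 6\ell-2\ell=4\ell .
\]
This contradicts~\eqref{eq:total}, which bounds every weight by $2^{2\ell}$.

\emph{Running time.} The function $\Phi$ is L$^\natural$-convex. Indeed, let $\bar s$ be the average of $s_\tau(w)$ and $s_\tau(w')$. Then
\[
s_\tau\big(\lfloor(w+w')/2\rfloor\big)\le\lceil\bar s\rceil\qquad\text{and}\qquad s_\tau\big(\lceil(w+w')/2\rceil\big)\le\lfloor\bar s\rfloor ,
\]
and the right-hand sides add up to $2\bar s$. We do not store the weights. Lemma~\ref{lem:count} evaluates $\Phi$ from the history of the call in time $(nT)^{O(k)}$. By Theorem~\ref{th:murota}, a round then takes time $(n\log_2\Delta)^{O(\log n)}$, apart from its recursive call. The recursion tree of $\mathsf A_J$ has depth $J$ and branching at most $T=\poly(n,\log\Delta)$. Each level adds a vector in $\{0,\dots,\Delta\}^n$ to the query point. The stated bounds follow.
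\end{proof}

\subsection{An exclusion oracle for large exponents}

In this subsection, $g$ is $p$-admissible for $y$, and the algorithm is given a number $q$ with $CL\le q\le p\le2q$. On a first reading one may take $q=p$. For a guess $b\in\R^n$, put
\[
e_u=b_u-\ip{a_u,y},\qquad e_{\max}=\max_ue_u,\qquad e_{\min}=\min_ue_u,\qquad\spr(b)=e_{\max}-e_{\min}.
\]
Then
\begin{equation}\label{eq:split}
\ip{a_u,x-y}=(\ip{a_u,x}-b_u)+e_u\qquad\text{and}\qquad M_b(y)=-e_{\min}.
\end{equation}

\begin{lemma}\label{lem:oracle}
There is a $\poly(n,L)$-time algorithm that, given $b\in\R^n$ and $D\in[\eps/(4n),S]$, returns an index $u$. If $D/8\le\spr(b)\le2D$, then $e_u<e_{\max}-\delta$, where $\delta=D/q$.
\end{lemma}

\begin{proof}
\emph{Parameters.} Let
\[
\kappa=e^{-128},\qquad\eta=\frac{\gamma\kappa}{32n},\qquad\xi=\frac{\eta\delta}{nS},\qquad U=1+6\ln(4n^2),\qquad W=U+6\ln(32/\xi).
\]
Since $q\le p_{\max}$, we have $W=O(L+\ln C)$, with an implied constant that does not depend on $C$. Fix $C\ge48$ so large that $CL\ge192W$ always holds. Then $p\ge192W$ and $W=O(L)$.

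\emph{The algorithm.} Find $x_0\in\cX$ that minimizes $M_b$ to within $\delta$. Define
\[
t_u(x)=\frac{\ip{a_u,x}-b_u-M_b(x_0)}{\delta},\qquad t(x)=\max_ut_u(x).
\]
Thus $t(x_0)=0$, and $t\ge-1$ on $\cX$. The \emph{leader} of $x$ is the first index attaining $t(x)$. Call $x$ \emph{inner} if $t(x)\le U$, and \emph{outer} otherwise. Let
\[
\tilde g(x)=\begin{cases}g(x)&\text{if $x$ is inner,}\\ x_0&\text{if $x$ is outer.}\end{cases}
\]
Apply Lemma~\ref{lem:ridge} to $\tilde g$, $\delta$, $\eta$ and the $t_u$, using the dictionary of Lemma~\ref{lem:window}. That dictionary has size $O(L)$ and $\Lambda=2^{O(L)}$, so we obtain $\mu$ in time $\poly(n,L)$.

Let $\beta$ be the $\mu$-mass of the outer points. If $\beta\ge4\eta/n$, return the index that leads the largest mass of outer points. Otherwise, return the index that leads the largest mass of inner points.

\emph{The potential in the window.} Assume $D/8\le\spr(b)\le2D$, and let $r=M_b(x_0)+e_{\max}$. By~\eqref{eq:split}, $r\le\spr(b)+\delta\le3D$. For a lower bound, take $v$ with $e_v=e_{\min}$, and let $v'$ be the index with $a_{v'}=-a_v$. Averaging these two terms of $M_b$ gives
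\[
M_b(x_0)\ge-\frac{b_v+b_{v'}}2=-\frac{e_v+e_{v'}}2\ge-\frac{e_{\min}+e_{\max}}2 .
\]
So $r\ge\spr(b)/2\ge D/16$. Consequently $\rho:=p\delta/r$ lies in $[1/3,32]$.

Put $c_u=(e_{\max}-e_u)/\delta\ge0$ and $\varphi(z)=(1+\rho z/p)_+^p$. By~\eqref{eq:split}, $\ip{a_u,x-y}=r+\delta(t_u(x)-c_u)$. Therefore
\[
Q(x):=\frac{\norm{A(x-y)}_p^p}{r^p}=\sum_u\varphi\big(t_u(x)-c_u\big).
\]
The function $\varphi$ is convex, nonnegative and nondecreasing, with $\varphi(0)=1$. We use the inequalities $1-s\ge e^{-2s}$ and $1+s\ge e^{s/2}$ for $s\in[0,1/2]$. They give
\begin{equation}\label{eq:values}
\varphi(-2)\ge e^{-4\rho}\ge\kappa,\qquad\varphi(U-1)\ge e^{(U-1)/6}=4n^2 .
\end{equation}
Let $\varphi_u(t)=\varphi(t-c_u)$ for $t\le U$, continued along its tangent line for $t>U$. Let $\bar Q(x)=\sum_u\varphi_u(t_u(x))$. This function is convex and nonnegative, and $\bar Q(x_0)\le n$. At inner points it has the same value and gradient as $Q$. By Lemma~\ref{lem:window}, every $\varphi_u'$ is $\xi$-represented. Hence
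\begin{equation}\label{eq:upper}
\E_{x\sim\mu}Z(x)\le3\eta,\qquad\text{where }Z(x)=\ip{\nabla\bar Q(x),x-\tilde g(x)} .
\end{equation}

\emph{The returned index.} Convexity and~\eqref{eq:admissible} give
\begin{align*}
Z(x)&\ge Q(x)-Q(g(x))\ge\gamma Q(x)\ge0&&\text{for inner }x,\\
Z(x)&\ge\bar Q(x)-\bar Q(x_0)\ge\bar Q(x)-n&&\text{for outer }x.
\end{align*}
Suppose that the returned index $u$ has $c_u\le1$. By~\eqref{eq:values}, an inner point led by $u$ has $Q(x)\ge\kappa$, and an outer point led by $u$ has $\bar Q(x)\ge4n^2$.

If $\beta\ge4\eta/n$, the outer points led by $u$ have mass at least $\beta/n$. Then
\[
\E Z\ge\frac\beta n\cdot4n^2-\beta n=3\beta n\ge12\eta .
\]
Otherwise $\beta<1/2$, and the inner points led by $u$ have mass at least $1/(2n)$. Then
\[
\E Z\ge\frac{\gamma\kappa}{2n}-\beta n\ge16\eta-4\eta=12\eta .
\]
Both cases contradict~\eqref{eq:upper}. So $c_u>1$, which is the claim.
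\end{proof}

The oracle carries no guarantee when the spread is small. The next proof shows that errors made there do no harm.

\begin{proposition}\label{prop:large}
Given $q$ with $CL\le q\le p\le2q$, one can locate $y$ in time $(n\log q)^{O(\log n)}\poly(L)$.
\end{proposition}

\begin{proof}
Start with $b=0$ and $D=S$, so that $\spr(b)\le D$. While $D>\eps/(4n)$, we run a stage that produces a guess of spread at most $D/2$, and then we halve $D$. There are $O(L)$ stages. At the end, we return a point $x$ that minimizes $M_b$ to within $D$. By~\eqref{eq:split},
\[
\norm{A(x-y)}_\infty\le M_b(x)+e_{\max}\le\spr(b)+D\le2D\le\frac{\eps}{2n}.
\]

It remains to describe a stage. Let $b$ be the initial guess, let $\delta=D/q$, and let $h_u=\lfloor(b_u-\ip{a_u,y})/\delta\rfloor$. Identify $z\in\Z^n$ with the guess $b-\delta z$. The errors of that guess, divided by $\delta$, exceed the entries of $e(z)=h-z$ by amounts in $[0,1)$. Write $\sigma(z)=\max_ve_v(z)-\min_ve_v(z)$. Then
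\begin{equation}\label{eq:round}
\big|\spr(b-\delta z)/\delta-\sigma(z)\big|<1 .
\end{equation}
Moreover, Lemma~\ref{lem:oracle} is an exclusion oracle for $h$. Its answer at $z$ is valid whenever $\spr(b-\delta z)/\delta\in[q/8,2q]$.

Let $\Delta=\lfloor q/(8J)\rfloor$, which is at least $2$ because $q\ge48L\ge16J$. Start from $z=0$, and repeat the following step $K=\lfloor n(q+1)/\Delta\rfloor+1=O(n\log n)$ times: obtain $u$ from Theorem~\ref{th:amplify} at $z$, and decrease $z_u$ by $\Delta$.

Call a step \emph{far} if it starts with $\sigma(z)\ge q/4+1$, and \emph{near} otherwise. We claim that $\sigma(z)\le q+1$ throughout. This holds initially by~\eqref{eq:round}. A near step increases $\sigma$ by at most $\Delta$, so it ends with $\sigma(z)\le q/4+1+\Delta\le q+1$.

In a far step, every queried point $z'$ has $|\sigma(z')-\sigma(z)|\le J\Delta\le q/8$. By~\eqref{eq:round}, all the answers are valid. So $e_u(z)\le\max_ve_v(z)-\Delta$, and the step leaves the maximum unchanged. It therefore does not increase $\sigma$, which proves the claim. It also decreases
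\[
\sum_v\Big(\max_{v'}e_{v'}(z)-e_v(z)\Big)
\]
by exactly $\Delta$. This sum is nonnegative and starts at no more than $n(q+1)$, so not all $K$ steps are far. From the first near step on, $\sigma(z)\le q/4+1+\Delta$. The final guess therefore has spread at most $\delta(q/4+2+\Delta)\le\delta(3q/8+2)\le D/2$.
\end{proof}

\subsection{Moderate exponents}

When a factor $\poly(p)$ is affordable, no amplification is needed. We follow the potential argument of~\cite{DFZ26}, but apply it one scale at a time. This allows us to approximate the potential when it is not a polynomial.

\begin{proposition}\label{prop:moderate}
If $g$ is $p$-admissible for $y$ and $p$ is given, then $y$ can be located in time $\poly(n,p,L)\cdot2^{O(L/p)}$. For even $p$ the time is $\poly(n,p,L)$.
\end{proposition}

\begin{proof}
If $p<3$ and $p\ne2$, iterate $g$ for $O(L/\gamma)=2^{O(L)}$ steps. Now assume that $p\ge3$ or $p=2$. Every $x_0\in\cX$ satisfies $\norm{A(x_0-y)}_p\le D$ with $D=mS$. It suffices to halve such a bound $O(L)$ times, stopping when $D\le\eps/(2n)$.

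For $i\in[m]$, let $t_i(x)=\ip{a_i,x-x_0}/D$ and $c_i=t_i(y)\in[-1,1]$. Let $\varphi_i(t)=|t-c_i|^p$ on $[-3,3]$, continued along its tangent lines outside this interval. Put $\bar Q(x)=\sum_i\varphi_i(t_i(x))$, so that $\bar Q(x_0)\le1$. Call $x$ \emph{inner} if $|t_i(x)|\le3$ for all $i$. Let $\tilde g=g$ at inner points and $\tilde g=x_0$ elsewhere.

At inner points, $\bar Q$ has the same value and gradient as $\norm{A(x-y)}_p^p/D^p$. At all other points, $\bar Q(x)\ge2^p$, so $\bar Q(x)-\bar Q(x_0)\ge\bar Q(x)/2$. In both cases, convexity and~\eqref{eq:admissible} give
\[
\ip{\nabla\bar Q(x),x-\tilde g(x)}\ge\gamma\,\bar Q(x).
\]
Apply Lemma~\ref{lem:ridge} with $\delta=D$, $\eta=\gamma2^{-p}/3$, and the dictionary of Lemma~\ref{lem:kink}. Here $\ln(1/\xi)=O(L+p)$, so the time is as claimed. The mean $\bar x$ of the resulting $\mu$ satisfies $\bar Q(\bar x)\le\E_\mu\bar Q\le2^{-p}$. Hence $\bar x$ is inner, and $\norm{A(\bar x-y)}_p\le D/2$.
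\end{proof}

\subsection{Main result}

\begin{theorem}\label{th:main}
There is a deterministic algorithm that, given $R$, $\eps$, $A$, $p\in[1,\infty]$, a well-described $\cX$, and an $(A,p)$-nonexpansive $f:\cX\to\cX$, computes an $\eps$-approximate fixed point of $f$ in time
\[
\poly(n,L)\cdot\min\Big\{\bar p,\ (n\log2\bar p)^{\log n}\Big\}^{O(1)}\cdot2^{O(L/p)},\qquad\bar p=\min(p,p_{\max}).
\]
For even $p$ the last factor can be dropped. In particular, the time is $(nL)^{O(\log n)}$ for every even $p$ and for every $p\in[L,\infty]$.
\end{theorem}

\begin{proof}
By Fact~\ref{fact:reduce}, it suffices to locate $y$ for a $\bar p$-admissible map. If $\bar p<CL$, then $\bar p=p$, and Proposition~\ref{prop:moderate} applies with $\poly(p)\le\poly(L)$. If $\bar p\ge CL$, then $2^{O(L/\bar p)}=O(1)$. We then use the faster of Proposition~\ref{prop:moderate} and Proposition~\ref{prop:large} with $q=\bar p$. The last assertion follows from $\log\bar p=O(L)$.
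\end{proof}

Taking $A=I$, so that $n=2d$, gives Theorem~\ref{th:informal}.

\section{Generalizations}

\subsection{Unknown exponents}

Proposition~\ref{prop:large} needs $p$ only to within a factor of two. So $O(L)$ guesses cover all large exponents at once.

\begin{theorem}\label{th:unknown}
Suppose $f$ is $(A,p)$-nonexpansive for an unknown $p$ that is either even or in $[2CL,\infty]$. Then an $\eps$-approximate fixed point can be computed in time $(nL)^{O(\log n)}$.
\end{theorem}

\begin{proof}
Replace $\eps$ by $\eps/m$. This changes $L$ to some $L'\le2L$, and we define $\gamma$ and $p_{\max}$ accordingly. The map $g$ of Fact~\ref{fact:reduce} does not depend on $p$. Run Proposition~\ref{prop:moderate} for every even exponent below $CL'$. Run Proposition~\ref{prop:large} for every $q=2^iCL'\le p_{\max}$ with $i\ge0$. The time bounds of these runs hold whether or not the guess is correct, and at least one guess is correct. Return the output that minimizes $\norm{A(f(x)-x)}_\infty$. This minimum is at most $\eps/m$, so $\norm{A(f(x)-x)}_p\le\eps$.
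\end{proof}

\subsection{Maps that contract only toward their fixed point}

\begin{theorem}\label{th:quasi}
Let $g:\cX\to\cX$ be any map. Suppose that, for a known $\gamma_0\in(0,1]$ and an unknown $y\in\cX$,
\[
\norm{A(g(x)-y)}_p\le(1-\gamma_0)\norm{A(x-y)}_p\qquad\text{for all }x\in\cX.
\]
Then a point with $\norm{A(x-y)}_p\le\eps$ can be computed within the time bounds of Theorem~\ref{th:main}, with $\eps\gamma_0$ in place of $\eps$.
\end{theorem}

\begin{proof}
With accuracy $\eps\gamma_0$ we have $2\gamma\le\gamma_0$. The proof of admissibility in Fact~\ref{fact:reduce} uses only the displayed inequality. Propositions~\ref{prop:large} and~\ref{prop:moderate} use only admissibility, and a point that locates $y$ has the required accuracy.
\end{proof}

\section{Discussion, Conclusion, and Future Directions}\label{sec:discussion}

The statement one would most like is a $\poly(d,L)$-time algorithm for every $p\in[1,\infty]$ and every well-described convex set. We have neither proved nor refuted it. Theorem~\ref{th:main} falls short of it in two ways.

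\subsection{Possibility of polynomial time for large exponents}

For $p\ge CL$, the only superpolynomial ingredient is Theorem~\ref{th:amplify}. A $\poly(n,\log\Delta)$-time version of that theorem would give $\poly(d,L)$ time for all even $p$ and all $p\ge L$, with no other change to the proof.

On the cube, the recursion of~\cite{Ope26} has constant branching. In ours, each vote for one index doubles the weight of experts spread over all the indices. Absorbing that increase can take order $n$ penalty rounds, and we do not know how to avoid paying this factor at every level.

\subsection{Small exponents that are not even}

The factor $2^{O(L/p)}$ comes from approximating $|t-c|^p$ near the unknown point $c$. On the cube, Fan and Kim~\cite{FK26} avoid this cost by steering each coordinate of the query away from the corresponding coordinate of the fixed point. On a general convex set the coordinates cannot be steered separately. We know of no $\poly(d,L)$-time algorithm for general convex sets when $p=1$ or $p=3$.

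\appendix

\section{Omitted details from Section~\ref{sec:main}}

\subsection{Summing over the experts}

\begin{lemma}\label{lem:count}
In the proof of Theorem~\ref{th:amplify}, after at most $T$ rounds, both $\Omega$ and $\Phi(w)$ can be computed with $(nT)^{O(k)}$ arithmetic operations, for any $w\in\{0,\dots,\Delta\}^n$.
\end{lemma}

\begin{proof}
The empty expert contributes $1$ to $\Omega$ and has score $0$. For the other experts, treat each of the $n^k$ index sequences $(u_1,\dots,u_k)$ separately. We must sum over $(g_1,\dots,g_k)\in[\Delta]^k$. Adopt the conventions $g_0=0$ and $w'_{u_0}=0$.

Let $w'$ range over $w$ and the vectors used in earlier rounds. For $0\le i<i'\le k$, consider the hyperplanes
\[
g_i-g_{i'}=w'_{u_i}-w'_{u_{i'}}\pm\tfrac12 .
\]
There are $H\le2k^2(T+1)$ of them. They contain no integer point, and they cut $\R^k$ into at most $(H+1)^k$ cells. On the integer points of one cell, the weak ordering of the numbers $g_i-w'_{u_i}$, for $0\le i\le k$, is fixed for each $w'$. So on such a cell the weight $\omega_\tau$ is a known constant, and $s_\tau(w)$ is a known affine function.

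The integer points of a cell that lie in $[\Delta]^k$ are described by \emph{difference constraints} $g_i-g_{i'}\le c_{ii'}$, with $c_{ii'}\in\Z$. Feasibility of such a system is a shortest-path problem. We can therefore list the nonempty cells by inserting the hyperplanes one at a time.

It remains to sum a polynomial over the integer solutions of such a system. We eliminate $g_k$. Keep only the tightest constraint for each ordered pair. Then $g_k$ has at most $k$ lower bounds and $k$ upper bounds, each of the form $g_i+c$ with $0\le i<k$. Split into at most $k^2$ cases according to which lower bound is largest and which upper bound is smallest, breaking ties by index. Require also that this lower bound not exceed this upper bound. Each case is a system of difference constraints in the remaining variables. Within a case, the sum over $g_k$ is a polynomial in those variables whose degree is larger by at most one.

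Eliminating all the variables gives at most $(k!)^2$ cases. Every polynomial that arises has degree at most $k+1$, and hence $2^{O(k)}$ monomials. So one cell costs $k^{O(k)}$ operations. Since $k=O(\log n)$, the lemma follows.
\end{proof}

\subsection{The two dictionaries}

\begin{lemma}\label{lem:window}
Let $\xi$, $U$ and $W$ be as in the proof of Lemma~\ref{lem:oracle}. There is a $2^{O(W)}$-dictionary of size $O(W)$, depending only on these numbers, with the following property. For all $p\ge192W$, $\rho\in[1/3,32]$ and $c\ge0$, it $\xi$-represents
\[
\psi(t)=\varphi'\big(\min(t,U)-c\big),\qquad\text{where }\varphi(z)=(1+\rho z/p)_+^p .
\]
\end{lemma}

\begin{proof}
Let $\chi(t)=\max\{-W,\min(t,U)\}/W\in[-1,1]$. The dictionary is $\chi,\chi^2,\dots,\chi^\ell$, with $\ell$ chosen below. For $z\le0$,
\[
0\le\varphi'(z)=\rho(1+\rho z/p)_+^{p-1}\le32e^{z/6}.
\]
Hence $\varphi'(z)\le\xi$ for $z\le U-W$. If $c\ge W$, then $0\le\psi\le\xi$ everywhere, and the zero function represents $\psi$.

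Now let $c<W$, and put $F(s)=\varphi'(Ws-c)$ for $s\in[-1,1]$. For complex $|s|\le2$ we have $|\rho(Ws-c)/p|\le96W/p\le1/2$. So $F$ extends analytically to this disc, where it is bounded by $K=32e^{96W}$. By Cauchy's estimate, its $j$th Taylor coefficient at $0$ has modulus at most $K2^{-j}$.

Let $F_\ell$ be the Taylor polynomial of degree $\ell$. On $[-1,1]$, both $|F-F_\ell|$ and $|F'-F_\ell'|$ are at most
\[
K\sum_{j>\ell}j2^{-j}=K(\ell+2)2^{-\ell}.
\]
This is at most $\xi/2$ for a suitable $\ell=O(W)$. Since $F'\ge0$, the polynomial $P(s)=F_\ell(s)+\xi s/2$ is nondecreasing on $[-1,1]$, and it is within $\xi$ of $F$ there.

Finally, $\psi(t)=F(\chi(t))$ for $t\ge-W$. For $t<-W$, both of these quantities lie in $[0,\xi]$. So $P\circ\chi$ is nondecreasing and within $2\xi$ of $\psi$ on all of $\R$.
\end{proof}

\begin{lemma}\label{lem:kink}
Let $p\ge3$ or $p=2$, and let $\xi\in(0,1]$. There is a $2^{O(p)}$-dictionary that, for every $c\in[-1,1]$, $\xi$-represents the function $\psi$ that equals $\frac{d}{dt}|t-c|^p$ on $[-3,3]$ and is continued as a constant on each side. Its size is $O\big((p+\ln(1/\xi))\,\xi^{-1/(p-2)}\big)$ for $p\ge3$, and it can be taken to be $O(p)$ for even $p$.
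\end{lemma}

\begin{proof}
Cut $[-3,3]$ into intervals $I$ of length $1/H$, with centers $t_I$. For $0\le j\le\ell$, let
\[
\chi_{I,j}(t)=\int_{I\cap(-\infty,t]}\big(2H(s-t_I)\big)^j\,ds .
\]
These functions are $1$-Lipschitz and bounded by $1$. It suffices to approximate $\psi'(s)=p(p-1)|s-c|^{p-2}$ on each $I$, to within $\xi/3$, by a nonnegative polynomial of degree at most $\ell$ in $2H(s-t_I)$ with coefficients $2^{O(p)}$. Integrating from $-3$ and adding $\psi(-3)$ then gives a nondecreasing function within $2\xi$ of $\psi$.

For even $p$, the function $\psi'$ is itself such a polynomial, with $H=1$ and $\ell=p-2$.

For general $p\ge3$, take $H=\lceil3(3p^2/\xi)^{1/(p-2)}\rceil$. If $|t_I-c|\le2/H$, then $0\le\psi'\le p^2(3/H)^{p-2}\le\xi/3$ on $I$, and we use the zero polynomial. Otherwise, $\psi'$ extends analytically to the disc $|s-t_I|\le1/H$, where it is bounded by $p^25^p$. Its Taylor polynomial of degree $\ell$ then has error at most $p^25^p2^{-\ell}$ on $I$. This is at most $\xi/6$ for a suitable $\ell=O(p+\ln(1/\xi))$. Adding $\xi/6$ makes the polynomial nonnegative on $I$, and Cauchy's estimate bounds its coefficients.
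\end{proof}

\end{document}
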